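\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hmargin=2.5cm,vmargin=2.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Pj}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\vN}{\mathrm L}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mob}{\mathrm{Mob}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
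\newcommand{\CR}{\mathrm{cr}}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\begin{document}

\title[W*-superrigidity of affine groups over number fields]{W*-superrigidity of affine groups and the reconstruction of number fields from II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field and let $\Gamma\subseteq\SL_2(\cO_K)$ be Zariski dense. We prove that every countable group whose von Neumann algebra is stably isomorphic to that of $\cO_K^2\rtimes\Gamma$ is an extension of $\Gamma$ by $\cO_K^2$. In particular, $\Z^2\rtimes\Gamma$ is W*-superrigid for every non-abelian free subgroup $\Gamma\subseteq\SL_2(\Z)$, and exactly two groups have the von Neumann algebra $\vN(\Z^2\rtimes\SL_2(\Z))$. From any *-isomorphism between corners of the factors $\vN(\cO_K^2\rtimes\SL_2(\cO_K))$ we construct an isomorphism of the number fields. The main step is an orbit equivalence rigidity theorem for toral actions, proved by recovering cross-ratios from entropy.
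\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Several operator algebras have been attached to a number field $K$, and a recurring problem is to decide how much of $K$ can be read off from the algebra. Cornelissen and Marcolli studied this problem for Bost--Connes systems \cite{CM}, and Li for $ax+b$-semigroups \cite{Li}. Kubota and Takeishi proved that the Bost--Connes C*-algebra is a complete invariant \cite{KT}. Bruce and Takeishi then treated $\mathfrak A_K=C_0(\mathbb A_{K,f})\rtimes K^*$, which is isomorphic to the group C*-algebra of the affine group $\mathbb A_{K,f}\rtimes K^*$. They turned each *-isomorphism between full corners of two such algebras into a field isomorphism \cite{BT}. See \cite{BT2} for the full adele ring and \cite{BL} for a groupoid analogue.

These theorems share two restrictions. First, they use primitive ideals, K-theory or a prescribed topological groupoid, and this structure is lost in the weak closure. For instance, the group von Neumann algebra $\vN(K\rtimes K^*)$ is the hyperfinite II$_1$ factor for every $K$ \cite{Co}. Second, they compare an algebra only with other members of the same family. We remove both restrictions by passing from the affine line to the affine plane, that is, to the groups
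\[
G_K:=\cO_K^2\rtimes\SL_2(\cO_K).
\]

The factor $\vN(G_\Q)=L^\infty(\T^2)\rtimes\SL_2(\Z)$ is a basic example in deformation/rigidity theory. Popa proved that its fundamental group is trivial and that the underlying equivalence relation has countable outer automorphism group \cite{Po1}. It has a unique Cartan subalgebra by work of Popa and Vaes \cite{PV}. To our knowledge, it has remained unknown which groups give rise to this factor, and when two subgroups of $\SL_2(\Z)$ act on $\T^2$ in an orbit equivalent way.

A countable group $G$ is \emph{W*-superrigid} if $\vN(\Lambda)\cong\vN(G)$ implies $\Lambda\cong G$ for every countable group $\Lambda$. The first examples are the generalised wreath products of Ioana, Popa and Vaes \cite{IPV}, and the first with property (T) are wreath-like products \cite{CIOS}. Property (T) alone is not sufficient \cite{Zh}. A recent preprint \cite{OAI} describes all finite index bimodules between the factor of a property (T) lattice and an arbitrary ICC group factor. On the dynamical side, Furman proved orbit equivalence rigidity for $\SL_n(\Z)\curvearrowright\T^n$ when $n\geq3$ \cite{Fu2,Fu3}, using Zimmer's cocycle superrigidity theorem. No such theorem holds for $\SL_2(\Z)$ or its free subgroups, since their orbit relations are treeable. Bader, Furman and Sauer obtained rigidity for lattices in $\SL_2(\R)$, but under an integrability hypothesis \cite{BFS} that an isomorphism of factors does not supply.

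\subsection{Main results}
We call $\Gamma\subseteq\SL_2(\cO_K)$ \emph{Zariski dense} if it is Zariski dense in the real algebraic group $\SL_2(K\otimes_\Q\R)$. Subgroups of finite index have this property, and for $K=\Q$ it is equivalent to non-amenability. We write $M^t$ for the amplification of a II$_1$ factor $M$ by $t>0$.

\begin{theorem}\label{thm:main}
Let $K$ be a number field, let $\Gamma\subseteq\SL_2(\cO_K)$ be Zariski dense, and put $G=\cO_K^2\rtimes\Gamma$. Let $\Lambda$ be any countable group and $\varphi\colon\vN(\Lambda)\to\vN(G)^t$ a *-isomorphism. Then $t=1$, and there are an abelian normal subgroup $N\subseteq\Lambda$, isomorphisms $\delta_0\colon N\to\cO_K^2$ and $\delta\colon\Lambda/N\to\Gamma$, and a unitary $u\in\vN(G)$ such that
\[
u\varphi(\lambda_n)u^*\in\T\,u_{\delta_0(n)}\quad(n\in N),\qquad
u\varphi(\lambda_s)u^*\in\vN(\cO_K^2)\,u_{\delta(sN)}\quad(s\in\Lambda).
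\]
Here $\lambda_s$ and $u_g$ are the canonical unitaries. In particular, $\Lambda$ is an extension of $\Gamma$ by the $\Gamma$-module $\cO_K^2$.
\end{theorem}

\begin{corollary}\label{cor:groups}
\begin{enumerate}[\upshape(i)]
\item If $\Gamma$ is Zariski dense and $H^2(\Gamma,\cO_K^2)=0$, then $\cO_K^2\rtimes\Gamma$ is W*-superrigid. This applies to $\Z^2\rtimes\Gamma$ for every non-abelian free subgroup $\Gamma\subseteq\SL_2(\Z)$.
\item For non-amenable $\Gamma,\Gamma'\subseteq\SL_2(\Z)$, we have $\vN(\Z^2\rtimes\Gamma')\cong\vN(\Z^2\rtimes\Gamma)^t$ if and only if $t=1$ and $\Gamma,\Gamma'$ are conjugate in $\GL_2(\Z)$.
\item For each $K$, only finitely many groups $\Lambda$, up to isomorphism, satisfy $\vN(\Lambda)\cong\vN(G_K)$. For $K=\Q$ there are exactly two: $\Z^2\rtimes\SL_2(\Z)$ and the unique non-split extension of $\SL_2(\Z)$ by $\Z^2$.
\end{enumerate}
\end{corollary}

For number fields we obtain a von Neumann algebraic counterpart of \cite[Theorem~1.1]{BT}.

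\begin{theorem}\label{thm:fields}
For number fields $K$ and $K'$, the following are equivalent:
\begin{enumerate}[\upshape(i)]
\item $K\cong K'$;
\item $C^*_r(G_K)$ and $C^*_r(G_{K'})$ are Morita equivalent;
\item $p'\vN(G_{K'})p'\cong p\vN(G_K)p$ for some nonzero projections $p$ and $p'$.
\end{enumerate}
Moreover, each *-isomorphism as in {\upshape(iii)} canonically determines a field isomorphism $K'\to K$.
\end{theorem}

All of these results rest on the following theorem. Let $X$ be the torus dual to $\cO_K^2$.

\begin{theorem}\label{thm:OE}
Let $\Gamma\subseteq\SL_2(\cO_K)$ be Zariski dense, and let $\cR$ be the orbit relation of $\Gamma\curvearrowright X$. Let a countable group $Q$ act by automorphisms on a compact metrisable abelian group $Y$, essentially freely and ergodically for Haar measure. Suppose we are given an isomorphism from its orbit relation onto $\cR^t$. Then $t=1$, and after composition with an element of the full group of $\cR$, the isomorphism becomes an affine homeomorphism $Y\to X$ conjugating $Q$ onto $\Gamma$.
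\end{theorem}

For example, the outer automorphism group of the orbit relation of $\SL_2(\Z)\curvearrowright\T^2$ has order two (Proposition~\ref{prop:out}).

\subsection{Outline of the proof}
The first part of the proof is von Neumann algebraic. We show that the Cartan subalgebra $L^\infty(X)$ comes from an abelian normal subgroup $N$ of $\Lambda$. This uses the comultiplication of $\vN(\Lambda)$, as in \cite{IPV}, and the normaliser theorem of Brothier, Deprez and Vaes \cite{BDV}. The idea of locating a subgroup through centralisers is taken from Ioana's ultrapower technique, see \cite[\S4]{DHI}. We are then in the situation of Theorem~\ref{thm:OE}, with $Y=\widehat N$ and $Q=\Lambda/N$.

The second part is dynamical. Let $\alpha\colon Q\times Y\to\Gamma$ be the cocycle of the orbit equivalence. The arguments of Ruelle \cite{Ru} and Ma\~n\'e \cite{Ma} for Pesin's entropy formula turn out to work for transformations that are linear on finitely many \emph{measurable} pieces of a torus. We apply the formula to transformations of $Y\times Y$ that move points along $Q$-orbits. Any two of $y$, $y'$ and $y+y'$ can serve as coordinates, and entropy does not depend on the choice. It follows that $\alpha(q,y)$ and $\alpha(q,y')$ have the same growth rate along every such transformation for which the cocycles take finitely many values.

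We then build graphs inside the orbits and compare two ways of routing paths through their vertices. The edge lengths, which we cannot control, cancel in this comparison, and what remains is a cross-ratio. This replaces the classical passage from lengths of closed geodesics to cross-ratios \cite{Ot}, and it requires no integrability of $\alpha$. Equality of cross-ratios makes the two cocycles cohomologous, and Furman's construction \cite{Fu1} gives a representation of $Q$. Two applications of the measure classification of Benoist and Quint \cite{BQ} finish the proof. One identifies the image of the representation, and the other identifies the group law of $Y$.

\subsection{Structure of the paper}
In \S\ref{sec:prelim} we fix notation and state the results that we quote. The subgroup $N$ is constructed in \S\ref{sec:N}. The entropy argument is in \S\ref{sec:entropy}, and Theorems~\ref{thm:OE} and~\ref{thm:main} are proved in \S\ref{sec:dyn}. Theorem~\ref{thm:fields} is proved in \S\ref{sec:fields} and Corollary~\ref{cor:groups} in \S\ref{sec:groups}. We end with some remarks in \S\ref{sec:remarks}.

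\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and terminology}
Tracial von Neumann algebras have separable predual, their traces are denoted by $\tau$, and $E_B$ is the trace-preserving expectation onto a subalgebra $B$. A subalgebra is \emph{regular} if its normaliser generates the ambient algebra. A group is \emph{ICC} if its nontrivial conjugacy classes are infinite. Haar probability measures are denoted by $m$, and identities between measurable maps hold almost everywhere. We use the correspondence between Cartan subalgebras and equivalence relations from \cite{FM}.

An action by automorphisms on a compact abelian group $Y$ is ergodic exactly when every nontrivial character has an infinite orbit. In that case, every subgroup of finite index acts ergodically on $Y$ and on $Y\times Y$.

\subsection{Von Neumann algebraic background}
For unital subalgebras $B,C$ of a tracial von Neumann algebra $\cN$, we write $B\prec C$ if the following equivalent conditions of Popa hold (see \cite[\S2]{Po2} and \cite[\S3]{Va}).
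\begin{enumerate}[(a)]
\item For one, or equivalently every, group of unitaries generating $B$, no sequence $b_n$ in that group satisfies $\|E_C(xb_ny)\|_2\to0$ for all $x,y\in\cN$.
\item There are a normal, possibly non-unital *-homomorphism $\theta\colon B\to M_n(C)$ and a nonzero row $c\in M_{1,n}(\cN)$ with $bc=c\,\theta(b)$ for all $b\in B$.
\item The bimodule $L^2(\cN)\otimes_CL^2(\cN)$ has a nonzero $B$-central vector.
\end{enumerate}
We need three further facts. If $B\prec C$, then $C'\cap\cN\prec B'\cap\cN$ \cite[Lemma~3.5]{Va}. If $B\prec C$ are Cartan subalgebras of a II$_1$ factor, then they are unitarily conjugate \cite[Theorem~A.1]{Po1}. Finally, if $\vN(\Sigma)$ has a nonzero abelian projection, then the subgroup of elements with finite conjugacy class has finite index in $\Sigma$ and has finite commutator subgroup; this is Kaniuth's theorem \cite{Ka}.

\begin{theorem}[{\cite[Theorem~F and Examples~D]{BDV}}]\label{thm:BDV}
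Let $H_0$ be $\SL_2(\R)$ or $\SL_2(\C)$, let $\Phi\colon\cN\to\cN\vt\vN(H_0)$ be a coaction on a tracial von Neumann algebra, and let $B\subseteq\cN$ be injective. Then at least one of the following holds.
\begin{enumerate}[\upshape(1)]
\item The bimodule $L^2(\cN)\otimes L^2(H_0)$, with $x\cdot\xi\cdot y=\Phi(x)\xi(y\otimes1)$, has a nonzero $B$-central vector.
\item There is a state $\psi$ on $\cN\vt\mathbb B(L^2(H_0))$ with $\psi\circ\Phi=\tau$ that is invariant under $\mathrm{Ad}\,\Phi(u)$ for every unitary $u$ normalising $B$.
\end{enumerate}
\end{theorem}
The hypothesis in \cite{BDV} is that $B$ be $\Phi$-amenable. This follows from injectivity, by extending the expectation $\Phi(\cN)\to\Phi(B)$ to $\cN\vt\mathbb B(L^2(H_0))$.

\subsection{The groups and factors attached to a number field}\label{sec:setup}
Fix a number field $K$ of degree $d$. The letter $v$ ranges over its archimedean places, and $n_v=[K_v:\R]$. Put
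\[
V=\cO_K^2,\qquad X=\widehat V,\qquad H_v=\SL_2(K_v),\qquad H=\textstyle\prod_vH_v.
\]
The group $\SL_2(\cO_K)$ is an irreducible lattice in $H$. We write $e_w$ for the character of $X$ given by $w\in V$. The invariant pairing $\mathrm{Tr}_{K/\Q}\det(w,w')$ identifies the Lie algebra of $X$ equivariantly with $\prod_vK_v^2$.

Fix a Zariski dense subgroup $\Gamma\subseteq\SL_2(\cO_K)$. Its subgroups of finite index are Zariski dense too, so nonzero elements of $V$ have infinite orbits. Hence $\Gamma\curvearrowright X$ is ergodic. It is essentially free because $X$ is connected. So $M=\vN(V\rtimes\Gamma)$ is a II$_1$ factor with Cartan subalgebra $A=\vN(V)=L^\infty(X)$.

Let $\partial=\prod_v\Pj^1(K_v)$. The $d$ embeddings $K\to\C$ identify $\partial$ with the fixed set of an antiholomorphic involution of $\Pj^1(\C)^d$. Let $\Mob$ be the centraliser of this involution in $\Aut(\Pj^1(\C)^d)=\mathrm{PGL}_2(\C)^d\rtimes S_d$. This is a real linear algebraic group. Its identity component $\Mob^0$ is the image of $H$, and has trivial centraliser in $\Mob$. We denote the image of $g\in H$ by $\bar g$ and the image of $\SL_2(\cO_K)$ by $\Theta$. The kernel of $\Gamma\to\bar\Gamma$ is $\Gamma_0=\Gamma\cap\{\pm1\}$.

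\subsection{Ergodic-theoretic background}
We use the following known results.
\begin{enumerate}[(E1)]
\item Every Zariski dense subgroup of $H$ contains a finitely generated Zariski dense subgroup \cite[Theorem~3]{Ti}.
\item Let $E$ be a finite-dimensional real or complex representation of $H$. A probability measure on the Grassmannian of $E$ that is invariant under a Zariski dense subgroup is carried by the $H$-fixed points. Indeed, its stabiliser is algebraic \cite[Theorem~3.2.4]{Zi}, and recurrent points of unipotent one-parameter groups are fixed.
\item In a unitary representation of $H$, a vector fixed by a subgroup with unbounded projection to every $H_v$ is fixed by $H$ \cite{HM}.
\item Let $(z_n)$ be an ergodic stationary Markov chain on a standard Borel space, and let $g(z_0,z_1)\in H_v$ have integrable $\log\|g\|$. If the top Lyapunov exponent is zero, then there is a measurable family of probability measures $\mu_z$ on $\Pj^1(K_v)$ with $g(z_0,z_1)\mu_{z_0}=\mu_{z_1}$ almost surely. This is Furstenberg's criterion for Markov chains, see \cite{Le}.
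\item Let $\Theta_1$ be a lattice in a real Lie group $L$. Let $\Gamma_1\subseteq L$ be finitely generated, and suppose that the Zariski closure of $\mathrm{Ad}\,\Gamma_1$ is Zariski connected and semisimple with no compact factor. Then every ergodic $\Gamma_1$-invariant probability measure on $L/\Theta_1$ is carried by a single orbit of its stabiliser \cite[Theorem~1.1]{BQ}.
\end{enumerate}

\begin{lemma}\label{lem:BQ}
Let $\Gamma_1\subseteq H$ be finitely generated and Zariski dense.
\begin{enumerate}[\upshape(i)]
\item Suppose $\Gamma_1\subseteq\SL_2(\cO_K)$. Every ergodic $\Gamma_1$-invariant probability measure on $X^n$ is the average of the Haar measures on finitely many cosets of a subtorus. Every $\Gamma_1$-invariant probability measure on $X$ is the sum of an atomic measure and a multiple of $m$.
\item Every $\bar\Gamma_1$-invariant probability measure on $\Theta\backslash\Mob$ is the sum of an atomic and an absolutely continuous measure.
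\end{enumerate}
\end{lemma}
\begin{proof}
(i) The first claim is (E5) for $L=X^n\rtimes\Gamma_1$. Every finite index subgroup of $\Gamma_1$ acts irreducibly on $V\otimes\Q$. So for $n=1$ the subtorus is $0$ or $X$, and finite orbits consist of torsion points, of which there are countably many.

(ii) The Lie algebra of the stabiliser of an ergodic component is normalised by $\Gamma_1$, so it is an ideal. If it is nonzero, then the component is invariant under some $H_v$, and hence under $H$ by irreducibility of $\Theta$. If it is zero, then by (E5) the component is carried by a finite orbit. If $\Theta g$ has finite orbit, then conjugation by $g$ maps a finite index subgroup of $\bar\Gamma_1$ into $\Theta$. There are countably many such homomorphisms, and each determines $g$. So there are only countably many finite orbits.
\end{proof}

\section{Reconstruction of the translation subgroup}\label{sec:N}

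In this section $\cM=\vN(\Lambda)$ is identified with $M^t$. We write $\cM=p(M\otimes M_k(\C))p$ with $p\in A\otimes\C^k$, and we let $\cA=p(A\otimes\C^k)$ be the corresponding Cartan subalgebra.

\begin{proposition}\label{prop:N}
There is an abelian normal subgroup $N\subseteq\Lambda$ such that $\vN(N)$ is unitarily conjugate to $\cA$.
\end{proposition}

Put $\cN=\cM\vt\cM$, and let $\Delta\colon\cM\to\cN$ be the comultiplication $\Delta(\lambda_s)=\lambda_s\otimes\lambda_s$. Since $\cM$ is a factor, $\Lambda$ is ICC, and therefore $\Delta(\cM)'\cap\cN=\C$.

\subsection{The position of regular subalgebras}

\begin{lemma}\label{lem:regular}
If $B\subseteq\cM$ is injective and regular, then $\Delta(B)\prec\cM\vt\cA$.
\end{lemma}
\begin{proof}
A unitary representation $U$ of $\Gamma$ on a Hilbert space $\mathcal K$ gives a normal *-homomorphism $\Phi_U(au_g)=au_g\otimes U_g$ on $M\otimes M_k(\C)=(A\otimes M_k(\C))\rtimes\Gamma$. It restricts to a map $\cM\to\cM\vt\mathbb B(\mathcal K)$. Let $\cH(U)$ be the $\cN$-bimodule $L^2(\cN)\otimes\mathcal K$ with left action $\mathrm{id}\otimes\Phi_U$. Then $\cH(U)\otimes_\cN\cH(U')\cong\cH(U\otimes U')$.

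Let $U^v$ be the representation of $\Gamma$ on $L^2(H_v)$ by left translation, and write $\Phi_v=\Phi_{U^v}$. We apply Theorem~\ref{thm:BDV} to $\Delta(B)$ and the coaction $\mathrm{id}\otimes\Phi_v$. Suppose that (2) holds. The state is normal on the image of $\cN$, and $B$ is regular, so by the Cauchy--Schwarz inequality the state is central for the image of $\Delta(\cM)$. Its restriction $\psi$ to $1\otimes\cM\vt\mathbb B(L^2(H_v))$ is then invariant under each $\mathrm{Ad}\,\Phi_v(\lambda_s)$, and hence is $\Phi_v(\cM)$-central. Choose finitely many partial isometries $c_i\in M\otimes M_k(\C)$ with $c_i^*c_i\leq p$ and $\sum c_ic_i^*=1$. The functional $\sum_i\psi(\Phi_v(c_i)^*\,\cdot\,\Phi_v(c_i))$ is positive, nonzero and $\Phi_v(M\otimes M_k(\C))$-central. On $1\otimes L^\infty(H_v)$ it gives a $\Gamma$-invariant mean, and thus a $\Gamma$-invariant probability measure on $\Pj^1(K_v)$. This contradicts (E2). So each $\cH(U^v)$ has a nonzero $\Delta(B)$-central vector.

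This property passes to tensor products. Indeed, let $\xi$ and $\xi'$ be nonzero $\Delta(B)$-central vectors in two $\cN$-bimodules. After cutting by projections in $\Delta(B)'\cap\cN$, we may assume that they are left and right bounded. For $u$ in the normaliser of $\Delta(B)$, the vector $\xi\otimes_\cN u\xi'u^*$ is $\Delta(B)$-central. Its squared norm is $\tau(aubu^*)$, where $a,b\in\cN$ are fixed nonzero positive elements. The normaliser has trivial relative commutant, so $\tau(b)1$ is in the closed convex hull of the elements $ubu^*$. Hence the norm is nonzero for some $u$.

Since $\Gamma$ is discrete in $H$, the representation $\bigotimes_vU^v$ is a multiple of the regular representation. So $\cH(\ell^2\Gamma)$ has a nonzero $\Delta(B)$-central vector. This means that $\Delta(B)$ intertwines into $\cM\vt(A\otimes M_k(\C))$ inside $\cM\vt(M\otimes M_k(\C))$. The $c_i$ above can be chosen to normalise $A\otimes\C^k$, so $E_{A\otimes M_k(\C)}$ is a finite sum of maps of the form $z\mapsto aE_\cA(pbzb'p)a'$. Condition (a) now gives $\Delta(B)\prec\cM\vt\cA$.
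\end{proof}

\subsection{Large subgroups}
Write $a=\sum_sa_s\lambda_s$ for the Fourier expansion of $a\in\cM$. We call a subgroup $\Pi\subseteq\Lambda$ \emph{large} if for every $\varepsilon>0$ there is a finite set $F\subseteq\Lambda$ such that $\sum_{s\notin F\Pi}|a_s|^2<\varepsilon$ for all unitaries $a\in\cA$. Overgroups and finite index subgroups of large subgroups are large. So is the intersection of two large subgroups, since $F\Pi\cap F'\Pi'$ is a finite union of cosets of $\Pi\cap\Pi'$.

\begin{lemma}\label{lem:large}
A subgroup $\Pi$ is large if and only if $\cA\prec\vN(\Pi)$. In particular, conjugates of large subgroups are large.
\end{lemma}
\begin{proof}
Largeness implies condition (a). Conversely, suppose that $\cA\prec\vN(\Pi)$. For subalgebras $B,C\subseteq\cN$ with unit balls $B_1,C_1$, let $I(B,C)$ be the linear space of those $c\in\cN$ for which $B_1c\subseteq c_1C_1+\dots+c_nC_1$ for some $c_1,\dots,c_n\in\cN$. We have $I(B,C)\,I(C,D)\subseteq I(B,D)$.

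The space $I_0=I(\Delta(\cA),\cM\vt\cA)$ is nonzero by Lemma~\ref{lem:regular} and (b). It is invariant under left multiplication by the normaliser of $\Delta(\cA)$ and right multiplication by the normaliser of $\cM\vt\cA$. The projection onto its closure in $L^2(\cN)$ therefore lies in $\Delta(\cM)'\cap\cN=\C$. So $I_0$ is dense.

Let $b\in\cM$ be a nonzero entry of a row as in (b) for $\cA\prec\vN(\Pi)$. Multiplying the row on the left by a unitary normalising $\cA$, we may assume that $\tau(b)\neq0$. Using $\mathrm{id}\otimes\theta$, we see that $1\otimes b\in I(\cM\vt\cA,\cM\vt\vN(\Pi))$. Since $I_0$ is dense, given $\varepsilon>0$ there is
\[
c\in I_0(1\otimes b)\subseteq I(\Delta(\cA),\cM\vt\vN(\Pi))\quad\text{with}\quad\|c-1\otimes b\|_2<\varepsilon.
\]
Let $c_1,\dots,c_n$ be as in the definition of $I$. The projection $P_F$ onto $\ell^2(\Lambda\times F\Pi)$ commutes with the right action of $\cM\vt\vN(\Pi)$. Choose $F$ finite with $\sum_i\|(1-P_F)c_i\|_2<\varepsilon$. Then $\|(1-P_F)(\Delta(a)(1\otimes b))\|_2<2\varepsilon$ for every unitary $a\in\cA$. The Fourier coefficient of $\Delta(a)(1\otimes b)$ at $(s,s)$ is $a_s\tau(b)$. Hence $|\tau(b)|^2\sum_{s\notin F\Pi}|a_s|^2<4\varepsilon^2$.
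\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:N}]
Let $\Sigma$ be the set of $s\in\Lambda$ whose centraliser $C(s)$ is large. It is a normal subgroup.

We first show that $\Sigma$ is large. As a $\Delta(\cM)$-bimodule, $L^2(\cN)$ is the direct sum, over the conjugacy classes $[s]$, of the spaces
\[
\ell^2\{(r,r'):r^{-1}r'\in[s]\}\cong L^2(\cM)\otimes_{\vN(C(s))}L^2(\cM).
\]
By (c) and Lemma~\ref{lem:large}, only the summands with $s\in\Sigma$ contain nonzero $\Delta(\cA)$-central vectors. Thus $\Delta(\cA)'\cap\cN\subseteq\vN(\Sigma_2)$, where $\Sigma_2=\{(r,r'):r^{-1}r'\in\Sigma\}$. Taking relative commutants in $\Delta(\cA)\prec\cM\vt\cA$ gives $1\otimes\cA\prec\vN(\Sigma_2)$. For $a\in\cA$ we have
\[
\|E_{\vN(\Sigma_2)}(\lambda_r\otimes\lambda_sa\lambda_{s'})\|_2=\|E_{\vN(\Sigma)}(\lambda_{r^{-1}s}\,a\,\lambda_{s'})\|_2.
\]
So $\cA\prec\vN(\Sigma)$ by (a), and $\Sigma$ is large.

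Next, let $\Sigma_0\subseteq\Sigma$ be finitely generated. Its centraliser is large, so taking relative commutants gives $\vN(\Sigma_0)\prec\cA$. Hence $\vN(\Sigma_0)$ has a nonzero abelian projection, and $\Sigma_0$ is amenable by Kaniuth's theorem. Therefore $\Sigma$ is amenable, and Lemma~\ref{lem:regular} gives $\Delta(\vN(\Sigma))\prec\cM\vt\cA$. Testing (a) on the unitaries $\lambda_s\otimes\lambda_s$ with $s\in\Sigma$, we obtain $\vN(\Sigma)\prec\cA$.

Let $N$ consist of the elements of $\Sigma$ with finite conjugacy class in $\Sigma$. By Kaniuth's theorem, $N$ has finite index in $\Sigma$ and $[N,N]$ is finite. Both are normal in the ICC group $\Lambda$, so $N$ is abelian. It is also large. If $s\in\Lambda$ has a finite orbit under conjugation by $N$, then $C(s)$ contains a finite index subgroup of $\Sigma$. This implies first that $s\in\Sigma$ and then that $s\in N$. So $\vN(N)$ is maximal abelian, and hence a Cartan subalgebra. Since $\cA\prec\vN(N)$, the two are unitarily conjugate.
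\end{proof}

\section{Entropy and cross-ratios}\label{sec:entropy}

\subsection{An entropy formula}
For $g\in\GL_n(\R)$ with singular values $s_i$, put $\ell(g)=\sum_i\log^+s_i$. This is the logarithm of the norm of $g$ on the exterior algebra, so $\ell$ is subadditive. A change of Euclidean norm changes $\ell$ by a bounded amount. We write $h$ for Kolmogorov--Sinai entropy and $\mathsf H$ for Shannon entropy.

\begin{proposition}\label{prop:pesin}
Let $T$ be an automorphism of a standard probability space $(\Omega,\mu)$. Let $x\colon\Omega\to\R^n/\Z^n$ be a Borel map that is at most $C$-to-one and satisfies $x_*\mu\leq Cm$. Suppose that $x(T\omega)=g(\omega)x(\omega)$, where $g\colon\Omega\to\GL_n(\Z)$ is measurable and takes finitely many values. Put $g_l(\omega)=g(T^{l-1}\omega)\cdots g(\omega)$. Then
\[
h(T)=\lim_{l\to\infty}\frac1l\int_\Omega\ell(g_l)\,d\mu.
\]
\end{proposition}
\begin{proof}
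The limit exists by subadditivity. Let $\cP_j$ be the pullback under $x$ of the partition into dyadic cubes of side $2^{-j}$, and let $\mathcal G_l$ be the finite partition given by the values of $g_l$.

\emph{Upper bound.} Choose a partition $\mathcal C$ into at most $C$ Borel sets on each of which $x$ is injective. The partitions $\cP_j'=\cP_j\vee\mathcal C$ increase and separate points, so $l\,h(T)=\lim_jh(T^l,\cP_j')$. Moreover,
\[
h(T^l,\cP'_j)\leq\mathsf H(T^{-l}\cP'_j\mid\cP'_j)\leq\log C+\mathsf H(\mathcal G_l\mid\cP_j')+\mathsf H(T^{-l}\cP_j\mid\cP_j\vee\mathcal G_l).
\]
The middle term on the right tends to $0$ as $j\to\infty$. The image of a dyadic cube under a matrix $g$ meets at most $C_ne^{\ell(g)}$ cubes of the same size, where $C_n$ depends only on $n$. So the last term is at most $\log C_n+\int\ell(g_l)\,d\mu$. Let $j\to\infty$, divide by $l$, and let $l\to\infty$.

\emph{Lower bound.} Choose $j$ so that $\varepsilon=2^{-j}\sqrt n$ satisfies $\varepsilon(1+\max\|g\|)<1$, and let $\mathcal Q_l=\bigvee_{i=0}^lT^{-i}(\cP_j\vee\mathcal G_1)$. Suppose $\omega$ and $\omega'$ lie in the same atom of $\mathcal Q_l$. For $0\leq i\leq l$, the point $x(T^i\omega')-x(T^i\omega)$ has a lift $t_i\in\R^n$ with $|t_i|\leq\varepsilon$. The vector $t_{i+1}-g(T^i\omega)t_i$ is integral and has norm less than $1$, so it is zero. Hence $t_0$ lies in the set $\{t:|t|\leq\varepsilon,\ |g_l(\omega)t|\leq\varepsilon\}$, whose volume is at most $(2\varepsilon)^ne^{-\ell(g_l(\omega))}$. Since $2\varepsilon<1$, the atom containing $\omega$ has measure at most $Ce^{-\ell(g_l(\omega))}$. Therefore $\mathsf H(\mathcal Q_l)\geq\int\ell(g_l)\,d\mu-\log C$, which gives the other inequality.
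\end{proof}

For $g\in H$ acting on $\prod_vK_v^2$, we have $\ell(g)=\sum_vn_v\log\|g_v\|$.

\subsection{The cocycles of an orbit equivalence}\label{sec:cocycles}
From now until the end of \S\ref{sec:law}, we work in the setting of Theorem~\ref{thm:OE}. The given isomorphism identifies $Y$ with a subset of $X\times\{1,\dots,k\}$ of measure $t$. Let $x\colon Y\to X$ be the projection. It is at most $k$-to-one, it satisfies $x_*m\leq(k/t)m$, and $y'\in Qy$ if and only if $x(y')\in\Gamma x(y)$. Define the cocycle $\alpha\colon Q\times Y\to\Gamma$ by
\[
x(qy)=\alpha(q,y)\,x(y).
\]

\begin{lemma}\label{lem:transfer}
\begin{enumerate}[\upshape(i)]
\item Let $\Psi$ be a measurable map from $Y$ to a standard Borel $\Gamma$-space with $\Psi(qy)=\alpha(q,y)\Psi(y)$. Then $\Psi=\Psi'\circ x$ for a $\Gamma$-equivariant map $\Psi'$ on $X$.
\item Let $Y'$ be a probability measure preserving $Q$-space. Let $\mu_{y,y'}$ be a measurable family of probability measures on the Grassmannian of a finite-dimensional representation of $H$, with $\mu_{qy,qy'}=\alpha(q,y)\mu_{y,y'}$. Then almost every $\mu_{y,y'}$ is carried by the $H$-fixed points.
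\end{enumerate}
\end{lemma}
\begin{proof}
For (i), put $\Psi'(gx(y))=g\Psi(y)$. This is well defined by freeness, and it is defined almost everywhere by ergodicity. For (ii), apply (i) to $\Psi(y)=\int\mu_{y,y'}\,dy'$. The measure $\int_X\Psi'\,dm$ is $\Gamma$-invariant, so (E2) applies.
\end{proof}

Let $Q$ act diagonally on $Z=Y\times Y$. For $z=(y,y')$ put
\[
p_1(z)=y,\qquad p_2(z)=y',\qquad p_3(z)=y+y',\qquad\alpha_a(qz,z)=\alpha(q,p_a(z))\quad(a=1,2,3).
\]
Give $Z\times\{1,2,3,4\}$ the product $\mu$ of Haar measure and counting measure, and write $z(\omega)$ for the first coordinate of a point $\omega$. We call a measure-preserving automorphism $T$ of a non-null subset $\Omega\subseteq Z\times\{1,2,3,4\}$ \emph{admissible} if $z(T\omega)\in Qz(\omega)$ and the three functions $\alpha_a(z(T\omega),z(\omega))$ take finitely many values. For such $T$ put
\[
\chi_a(T)=\lim_{l\to\infty}\frac1l\int_\Omega\ell\bigl(\alpha_a(z(T^l\omega),z(\omega))\bigr)\,d\mu(\omega).
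\]

\begin{corollary}\label{cor:drift}
For every admissible $T$, we have $\chi_1(T)=\chi_2(T)$.
\end{corollary}
\begin{proof}
For $a=1,2$, the map $(p_a,p_3)\colon Z\to Y\times Y$ is a measure-preserving equivariant bijection. So Proposition~\ref{prop:pesin} applies to the map $\Omega\to X\times X$ given by $\omega\mapsto(xp_a(z(\omega)),xp_3(z(\omega)))$, with $\mu$ normalised. It gives $\mu(\Omega)h(T)=\chi_a(T)+\chi_3(T)$ for both values of $a$, and all the terms are finite.
\end{proof}

\subsection{Boundary measures}
On $\Pj^1(K_v)$ we use the metric $d_v(\xi,\xi')=|\det(\xi,\xi')|$, where points are represented by unit vectors. For $g\in H_v$ with $\|g\|>1$, let $s(g)\in\Pj^1(K_v)$ be the direction most contracted by $g$. For $g\in H\times H$ with all components of norm greater than $1$, define $s(g)\in\partial\times\partial$ componentwise. Two points of $\partial\times\partial$ are \emph{transverse} if they differ in every component. Let $\beta=(\alpha_1,\alpha_2)$, a cocycle with values in $H\times H$.

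\begin{lemma}\label{lem:boundary}
There is a measurable family $(\nu_z)_{z\in Z}$ of probability measures on $\partial\times\partial$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item The measures $\nu_{qz}$ and $\beta(qz,z)\nu_z$ are equivalent.
\item Almost every pair of points, with respect to $\nu_z\otimes\nu_z$, is transverse.
\item The supports of both marginals of $\nu_z$ are Zariski dense in $\Pj^1(\C)^d$.
\item Let $O,O'\subseteq\partial\times\partial$ be open, and let $B,B'\subseteq Z$ be non-null sets with $\nu_z(O)>0$ on $B$ and $\nu_z(O')>0$ on $B'$. For every $R>1$ there are $q\in Q$ and a non-null set of $z\in B\cap q^{-1}B'$ on which $g=\beta(qz,z)$ has all components of norm greater than $R$ and satisfies $s(g)\in O$ and $s(g^{-1})\in O'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\kappa$ be a symmetric probability measure on $Q$ with full support, and write $\|\beta\|\geq1$ for the largest norm of a component of $\beta$. Consider the Markov chain on $Z$ that moves from $z$ to $qz$ with probability $\kappa(q)/\|\beta(qz,z)\|$ for $q\neq1$, and otherwise stays at $z$. Since $\|g^{-1}\|=\|g\|$ in $\SL_2$, the chain is reversible with respect to $m$. It is ergodic because $Q\curvearrowright Z$ is. Let $(z_n)_{n\in\Z}$ be the stationary chain. Then $\log\|\beta(z_1,z_0)\|$ is integrable, because $(\log r)/r$ is bounded for $r\geq1$.

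By (E4) and Lemma~\ref{lem:transfer}(ii), every component of $\beta$ has positive top Lyapunov exponent. By Oseledets' theorem, the norms of all components of $\beta(z_n,z_0)$ tend to infinity as $n\to\pm\infty$, and the limits
\[
\zeta^\pm=\lim_{n\to\pm\infty}s(\beta(z_n,z_0))
\]
exist. Their components are the stable and unstable directions, so $\zeta^+$ and $\zeta^-$ are transverse. Given $z_0=z$, the Markov property and reversibility show that $\zeta^+$ and $\zeta^-$ are independent with the same law. We call this law $\nu_z$, and (ii) follows.

Equivariance of the stable directions expresses $\nu_z$ as a convex combination, with positive weights, of the measures $\beta(qz,z)^{-1}\nu_{qz}$. Exchanging $z$ and $qz$ gives (i).

For (iii), fix $n\geq1$ and $a\in\{1,2\}$. Consider the space of polynomials of multidegree $(n,\dots,n)$ that vanish on the support of the $a$th marginal of $\nu_z$. By (i), this is an $\alpha_a$-equivariant family of proper subspaces of an irreducible representation of $H$. By Lemma~\ref{lem:transfer}(ii), they are zero.

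For (iv), choose $n_0$ so large that both of the following events have positive probability:
\begin{itemize}
\item $z_0\in B$, and for all $n\geq n_0$ the components of $\beta(z_n,z_0)$ have norm greater than $R$ and $s(\beta(z_n,z_0))\in O$;
\item $z_0\in B'$, and $s(\beta(z_{-n},z_0))\in O'$ for all $n\geq n_0$.
\end{itemize}
By ergodicity, for some $n\geq n_0$ it happens with positive probability that the first event holds and the second holds after shifting time by $n$. Then $z_0\in B$, $z_n\in B'$, and $g=\beta(z_n,z_0)$ has the required properties. Since $Q$ is countable, (iv) follows.
\end{proof}

\subsection{Recovering cross-ratios}
The next estimate is a standard ping-pong computation, compare \cite{Be}.

\begin{lemma}\label{lem:pingpong}
Let $\xi^1,\dots,\xi^4\in\Pj^1(K_v)$ be distinct. There is $C>0$ such that the following holds for all small $\eta>0$. Suppose $g_1,\dots,g_n\in H_v$ satisfy
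\[
\|g_l\|>1/\eta,\qquad d_v(s(g_l),\xi^{i_l})<\eta,\qquad d_v(s(g_l^{-1}),\xi^{j_l})<\eta,
\]
where $j_l\neq i_{l+1}$ for $l<n$. Then
\[
\Bigl|\log\|g_n\cdots g_1\|-\sum_{l\leq n}\log\|g_l\|-\sum_{l<n}\log d_v(\xi^{j_l},\xi^{i_{l+1}})\Bigr|\leq C(n\eta+1).
\]
\end{lemma}
\begin{proof}
For a unit vector $u$, the vector $gu$ has a component of length $\|g\|\,d_v(u,s(g))$ along $s(g^{-1})$ and an orthogonal component of length at most $\|g\|^{-1}$. Suppose that the direction of $u$ is within $2\eta$ of $\xi^j$, where $j\neq i_l$. For small $\eta$, it follows that the direction of $g_lu$ is within $2\eta$ of $\xi^{j_l}$, and that
\[
\log|g_lu|=\log\|g_l\|+\log d_v(\xi^j,\xi^{i_l})+O(\eta).
\]
By induction, the asserted estimate holds for $\log|g_n\cdots g_1u|$ whenever $u$ represents $\xi^j$ with $j\neq i_1$. Two such vectors form a basis, so it holds for the norm.
\end{proof}

For points of $\partial$ put
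\[
D(\xi,\xi')=\prod_vd_v(\xi_v,\xi'_v)^{n_v},\qquad
\CR(\xi^1,\xi^2,\xi^3,\xi^4)=\frac{D(\xi^1,\xi^2)D(\xi^3,\xi^4)}{D(\xi^1,\xi^4)D(\xi^3,\xi^2)}.
\]
We write points of $\partial\times\partial$ as $\zeta=(\zeta_1,\zeta_2)$. The following proposition is the central step of the paper.

\begin{proposition}\label{prop:cr}
For almost every $z$ and $\nu_z^{\otimes4}$-almost every $(\zeta^1,\dots,\zeta^4)$, we have
\[
\CR(\zeta^1_1,\dots,\zeta^4_1)=\CR(\zeta^1_2,\dots,\zeta^4_2).
\]
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:boundary}(ii), it suffices to prove the identity for a fixed pairwise transverse quadruple in the support of $\int\nu_z^{\otimes4}\,dm(z)$. Let $\eta>0$ be small, and let $O_i$ be the set of points at distance less than $\eta$ from $\zeta^i$ in every component. The set $B$ of those $z$ with $\nu_z(O_i)>0$ for all four $i$ is non-null. Say that $g\in H\times H$ has \emph{type} $(i,j)$ if its components have norm greater than $1/\eta$, $s(g)\in O_i$ and $s(g^{-1})\in O_j$. In that case $g^{-1}$ has type $(j,i)$.

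\emph{Step 1: a four-valent graph.} There is a measure-preserving automorphism $S$ of $B$ with $Sz\in Qz$ such that $\beta(Sz,z)$ always has type $(1,2)$. To see this, take a maximal injective partial map of $B$ with these properties. The complements in $B$ of its domain and range have equal measure, and by Lemma~\ref{lem:boundary}(iv) this measure is zero. In the same way, choose $S'$ with $\beta(S'z,z)$ of type $(3,4)$. Define a measure-preserving involution $r$ of $B\times\{1,2,3,4\}$ by
\[
r(z,1)=(Sz,2),\quad r(z,2)=(S^{-1}z,1),\quad r(z,3)=(S'z,4),\quad r(z,4)=(S'^{-1}z,3).
\]
We think of $(z,i)$ as a half-edge at the vertex $z$, and of $r$ as passing to the other half of the edge. If $r(z,i)=(z',j)$, then $\beta(z',z)$ has type $(i,j)$.

\emph{Step 2: pruning.} Choose an $r$-invariant set $\Omega_1$ with $\mu(\Omega_1)\geq\frac72m(B)$ on which the three functions $\alpha_a(z(r\omega),z(\omega))$ take finitely many values. For an $r$-invariant set $\Omega'$, let $\deg z$ be the number of half-edges of $\Omega'$ at $z$, and put
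\[
e(\Omega')=\mu(\Omega')-2m\{\deg\geq1\}=\int_{\{\deg\geq1\}}(\deg z-2)\,dm(z).
\]
Then $e(\Omega_1)\geq\frac32m(B)$. Form $\Omega_{n+1}$ from $\Omega_n$ by deleting the half-edges at vertices of degree one, together with their images under $r$. If these vertices have measure $\varepsilon$, then $\mu(\Omega_n)$ drops by at most $2\varepsilon$ and $m\{\deg\geq1\}$ drops by at least $\varepsilon$. So $e(\Omega_{n+1})\geq e(\Omega_n)$.

Let $\Omega=\bigcap_n\Omega_n$. The degree of each vertex stabilises, so $\Omega$ has no vertices of degree one, and $e(\Omega)\geq\frac32m(B)$ by dominated convergence. Let $B_4$ be the set of vertices of degree four in $\Omega$. Since $e(\Omega)\leq m(B)+m(B_4)$, we obtain
\begin{equation}\label{eq:B4}
m(B_4)\geq\tfrac12m(B).
\end{equation}

\emph{Step 3: two routings.} For each vertex $z$ of $\Omega$ we choose permutations $P_z$ and $P'_z$, without fixed points, of the half-edges of $\Omega$ at $z$. For $z\in B_4$ take $P_z=(12)(34)$ and $P_z'=(14)(23)$. At the other vertices let both be the cyclic permutation in increasing order. These define measure-preserving automorphisms $P$ and $P'$ of $\Omega$. The maps $T=P\circ r$ and $T'=P'\circ r$ are admissible.

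A $T$-orbit that arrives at $z$ through the half-edge $j$ leaves through $P_z(j)\neq j$. So Lemma~\ref{lem:pingpong} applies along the orbit, in every component. We sum over $v$ with weights $n_v$, integrate over $\Omega$, divide by the length of the orbit segment, and pass to the limit. For $a=1,2$ this gives
\[
\chi_a(T)=\int_\Omega\ell\bigl(\alpha_a(z(r\omega),z(\omega))\bigr)\,d\mu(\omega)+\int_\Omega\log D\bigl(\zeta^j_a,\zeta_a^{P_z(j)}\bigr)\,d\mu(z,j)+O(\eta\,m(B)).
\]
The implied constant depends only on $K$ and the quadruple. The same formula holds for $T'$ and $P'$, with the same first integral, which is finite. Subtracting,
\[
\chi_a(T)-\chi_a(T')=2m(B_4)\log\CR(\zeta_a^1,\dots,\zeta_a^4)+O(\eta\,m(B)).
\]
By Corollary~\ref{cor:drift}, the left side does not depend on $a$. By \eqref{eq:B4}, the logarithms of the two cross-ratios therefore differ by $O(\eta)$. Now let $\eta\to0$.
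\end{proof}

\section{Reconstruction of the dynamical system}\label{sec:dyn}

\subsection{A representation of the acting group}

\begin{lemma}\label{lem:mobius}
For almost every $z$ there is a unique $\Phi(z)\in\Mob$ such that $\zeta_2=\Phi(z)\zeta_1$ for $\nu_z$-almost every $\zeta$.
\end{lemma}
\begin{proof}
Let $E=\bigotimes_\sigma\mathrm{Sym}^2(\C^2)$, where $\sigma$ ranges over the embeddings $K\to\C$. The formula $\langle u^2,u'^2\rangle=\det(u,u')^2$ defines a nondegenerate symmetric bilinear form on each factor, and hence on $E$. For $\xi\in\partial$ put $\iota(\xi)=\bigotimes_\sigma\xi_\sigma^2$, where the $\xi_\sigma$ are unit vectors, chosen conjugate to each other for conjugate embeddings. Then $\langle\iota(\xi),\iota(\xi')\rangle=D(\xi,\xi')^2$. Projectively, $\iota$ is the restriction of the Segre--Veronese embedding $\Pj^1(\C)^d\to\Pj(E)$.

Fix a typical $z$. The function $R(\zeta,\zeta')=D(\zeta_1,\zeta'_1)^2/D(\zeta_2,\zeta'_2)^2$ is positive and symmetric. By Proposition~\ref{prop:cr}, it satisfies $R(\zeta^1,\zeta^2)R(\zeta^3,\zeta^4)=R(\zeta^1,\zeta^4)R(\zeta^3,\zeta^2)$ almost everywhere. Fubini's theorem and symmetry give $R(\zeta,\zeta')=c(\zeta)c(\zeta')$ for a positive function $c$.

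Let $E'$ be the smallest subspace of $E\oplus E$ containing $(\iota(\zeta_1),c(\zeta)\iota(\zeta_2))$ for almost every $\zeta$. It is totally isotropic for the difference of the forms on the two summands, so $\dim E'\leq\dim E$. By Lemma~\ref{lem:boundary}(iii), it projects onto both summands. Hence $E'$ is the graph of an invertible linear map. The corresponding projective map carries the support of the first marginal of $\nu_z$ onto the support of the second. Both are Zariski dense, so it restricts to an automorphism $\Phi(z)$ of $\Pj^1(\C)^d$. This automorphism sends a Zariski dense subset of $\partial$ into $\partial$, so it belongs to $\Mob$. Uniqueness also follows from Zariski density.
\end{proof}

\begin{proposition}\label{prop:rep}
There are a measurable map $f\colon Y\to\Mob$ and a homomorphism $\rho\colon Q\to\Mob$ such that
\begin{equation}\label{eq:untwist}
\bar\alpha(q,y)=f(qy)\rho(q)f(y)^{-1}.
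\end{equation}
For any such pair, the kernel of $\rho$ is finite, its image is discrete, and the Zariski closure of its image contains $\Mob^0$.
\end{proposition}
\begin{proof}
The map $\Phi$ has Borel graph, so it is measurable. By uniqueness and Lemma~\ref{lem:boundary}(i),
\begin{equation}\label{eq:Phi}
\Phi(qy,qy')=\bar\alpha(q,y')\,\Phi(y,y')\,\bar\alpha(q,y)^{-1}.
\end{equation}
So the map $\Phi(y,y'')^{-1}\Phi(y',y'')\Phi(y,y')$ from $Y^3$ to $\Mob\subseteq\Pj(\mathrm{End}\,E)$ is equivariant for conjugation by $\bar\alpha(q,y)$. By Lemma~\ref{lem:transfer}(ii), its values centralise $\Mob^0$, so they are trivial. Fixing a typical value of one variable, we get $\Phi(y,y')=f(y')f(y)^{-1}$ for a measurable map $f$. Now \eqref{eq:Phi} says that $f(qy)^{-1}\bar\alpha(q,y)f(y)$ does not depend on $y$. This defines $\rho$, which is a homomorphism by the cocycle identity.

Let $C_1\subseteq\Mob$ be compact with $m(f^{-1}(C_1))\geq\frac34$, and let $C_2\subseteq\Mob$ be any compact set. The set $F=\{g\in\Gamma:\bar g\in C_1C_2C_1^{-1}\}$ is finite. If $\rho(q)\in C_2$, then $\alpha(q,y)\in F$ on a set of measure at least $\frac12$. For each $y$, at most $k|F|$ elements $q$ satisfy $\alpha(q,y)\in F$. Hence $|\rho^{-1}(C_2)|\leq2k|F|$, so the kernel is finite and the image is discrete.

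Let $L$ be the Zariski closure of $\rho(Q)$. By Chevalley's theorem, $\Mob/L$ embeds equivariantly in a projective space. The map $y\mapsto f(y)L$ is $\alpha$-equivariant, so its values are fixed by $\Mob^0$ by Lemma~\ref{lem:transfer}(ii). Since $\Mob^0$ is normal, it lies in $L$.
\end{proof}

\begin{proposition}\label{prop:integral}
In \eqref{eq:untwist}, we may take $f$ and $\rho$ with values in $\bar\Gamma$.
\end{proposition}
\begin{proof}
By \eqref{eq:untwist}, we have $\bar\Gamma f(qy)=\bar\Gamma f(y)\rho(q)^{-1}$. So the distributions of $\bar\Gamma f$ on $\bar\Gamma\backslash\Mob$ and of $\Theta f$ on $\Theta\backslash\Mob$ are $\rho(Q)$-invariant. Suppose that the distribution of $\bar\Gamma f$ has an atom. The stabiliser of this atom has finite index in $Q$, so it acts ergodically on $Y$, and $\bar\Gamma f$ is constant. After multiplying $f$ on the right by a constant and conjugating $\rho$, both take values in $\bar\Gamma$.

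Suppose instead that there is no atom. Then the distribution of $\Theta f$ has none either, so it is absolutely continuous by (E1) and Lemma~\ref{lem:BQ}(ii). Hence $f$ has absolutely continuous distribution on $\Mob$. By (E3), the square root of the density of $\bar\Gamma f$ is $H$-invariant. So $\Gamma$ is a lattice in $H$, and has finite index in $\SL_2(\cO_K)$. In particular, every $w\in V$ is fixed by a nontrivial unipotent element of $\Gamma$.

Apply Lemma~\ref{lem:transfer}(i) to $y\mapsto f(y)\rho(Q)$. This gives a $\Gamma$-equivariant map $X\to\Mob/\rho(Q)$ with absolutely continuous distribution $\nu$. By (E3) again, $\nu$ is $H$-invariant. View $L^2(\nu)$ as a subspace of $L^2(X)$. The projection of $e_w$ to $L^2(\nu)$ is fixed by a nontrivial unipotent element of $\Gamma$. The powers of that element are unbounded in every $H_v$, so the projection is $H$-invariant. These projections span a dense subspace, so $H$ acts trivially on $L^2(\nu)$. This is impossible for an absolutely continuous measure on $\Mob/\rho(Q)$.
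\end{proof}

\subsection{Reconstruction of the group law}\label{sec:law}
Take $f$ and $\rho$ as in Proposition~\ref{prop:integral}. Put $Q_0=\ker\rho$ and $\bar X=X/\Gamma_0$, and define
\[
\pi\colon Y\to\bar X,\qquad\pi(y)=f(y)^{-1}\Gamma_0x(y).
\]
Then $\pi(qy)=\rho(q)\pi(y)$. The measure $\pi_*m$ is absolutely continuous and $\rho(Q)$-invariant. The preimage of $\rho(Q)$ in $\Gamma$ is Zariski dense and so acts ergodically on $X$. Hence $\pi_*m$ is the image of Haar measure. Outside a null set, $\pi(y')=\bar g\pi(y)$ with $g\in\Gamma$ implies that $y'=qy$ for some $q\in Q$, and then $\rho(q)=\bar g$ by freeness. It follows that $\rho(Q)=\bar\Gamma$ and that the fibres of $\pi$ are the orbits of the finite group $Q_0$. We use $\pi$ to identify
\[
L^2(X)^{\Gamma_0}=L^2(Y)^{Q_0}.
\]
Let $N=\widehat Y$, written additively, and let $e'_n$ be the character of $Y$ given by $n\in N$. The Hilbert space above has two orthogonal bases, consisting of the orbit sums
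\[
b_w=\sum_{w'\in\Gamma_0w}e_{w'}\quad(w\in V/\Gamma_0),\qquad c_n=\sum_{n'\in Q_0n}e'_{n'}\quad(n\in N/Q_0).
\]

\begin{lemma}\label{lem:bases}
These two bases agree up to scalar multiples.
\end{lemma}
\begin{proof}
Let $\Gamma_1\subseteq\Gamma$ be finitely generated and Zariski dense, and put $Q_1=\rho^{-1}(\bar\Gamma_1)$. If $n\in N$ has finite $Q_1$-orbit, then $c_n$ has finite $\Gamma_1$-orbit in $L^2(X)$. So $c_n$ is constant and $n=0$. Thus every finite index subgroup of $Q_1$ acts ergodically on $Y\times Y$.

Let $\bar\nu$ be the distribution of $(\pi(y),\pi(y'),\pi(y+y'))$ on $\bar X^3$. It is invariant and ergodic under every finite index subgroup of $\Gamma_1$. Take an ergodic component of its $\Gamma_0^3$-invariant lift to $X^3$ that projects to $\bar\nu$. By Lemma~\ref{lem:BQ}(i), this component is an average of Haar measures on cosets of a subtorus $J\subseteq X^3$. Each of these measures is invariant under a finite index subgroup, so each projects to $\bar\nu$. Any two of $y$, $y'$ and $y+y'$ are independent, so $J$ projects onto each pair of coordinates. Consequently, a nonzero element of the annihilator $J^\perp\subseteq V^3$ has no zero coordinate. An element of $J^\perp$ is therefore determined by its first coordinate.

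Fix $w\in V$. Convolution by $b_w$ on the group $Y$ preserves $L^2(Y)^{Q_0}$, and
\[
\langle b_w*b_{w'},b_{w''}\rangle=\int b_w\otimes b_{w'}\otimes\overline{b_{w''}}\,d\bar\nu.
\]
This vanishes unless $J^\perp$ meets $\{w\}\times\Gamma_0w'\times V$, which happens for at most one orbit $\Gamma_0w'$. So the convolution operator has rank at most one on $L^2(Y)^{Q_0}$. It is diagonal in the basis $(c_n)$, and its rank is the number of $Q_0$-orbits in the Fourier support of $b_w$ on $Y$. Hence $b_w$ is a multiple of some $c_n$. Every $c_n$ occurs, since the $b_w$ form a basis.
\end{proof}

\begin{lemma}\label{lem:affine}
We have $|Q_0|=|\Gamma_0|$, and $\pi$ lifts to an affine homeomorphism $\tilde\pi\colon Y\to X$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:bases}, the algebra $\C[N]^{Q_0}$ equals $\C[V]^{\Gamma_0}$, so it is finitely generated. The supports of a finite set of generators generate the group $N$. The torsion subgroup of $N$ is then finite and $Q$-invariant, so it is trivial by ergodicity. Thus $N$ is free abelian of finite rank, and $Q_0$ acts faithfully on it.

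The product $c_nc_{n'}$ is a combination, with positive coefficients, of the elements $c_{n+qn'}$ with $q\in Q_0$. These are distinct if $n'$ has trivial stabiliser and $n$ is a large multiple of $n'$. So $|Q_0|$ is the largest number of basis elements occurring in a product of two basis elements. The same description holds for $|\Gamma_0|$, and hence $|Q_0|=|\Gamma_0|$.

If both groups are trivial, then $e_w\circ\pi=\epsilon(w)e'_{n(w)}$ with $\epsilon(w)\in\T$. Necessarily $\epsilon$ is a character and $n\colon V\to N$ is an isomorphism, so $\pi$ is affine.

Suppose both groups have order two. Each $b_w$ is real-valued, so each $Q_0$-orbit in $N$ is symmetric. Thus $Q_0$ acts by $\pm1$. Comparing norms, each $b_w$ equals $\pm c_n$ for some $n$. Choose $y_0\in Y$ at which all these identities hold and such that $e'_n(y_0)\neq\pm1$ for $n\neq0$. Let $x_0\in X$ lie over $\pi(y_0)$. A number $z\in\T$ is determined up to inversion by $z+z^{-1}$. So for each $w$ there is a unique pair $(\epsilon(w),n(w))\in\{\pm1\}\times N$ with
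\[
e_w(x_0)=\epsilon(w)e'_{n(w)}(y_0),
\]
and it satisfies $b_w=\epsilon(w)c_{n(w)}$. By uniqueness, $\epsilon$ and $n$ are homomorphisms, and $n$ is bijective by Lemma~\ref{lem:bases}. Define $\tilde\pi$ by $e_w\circ\tilde\pi=\epsilon(w)e'_{n(w)}$. It lifts $\pi$ because the functions $b_w$ separate the points of $\bar X$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:OE}]
Two affine maps of a torus that agree on a non-null set are equal. For $q\in Q$, the affine map $\tilde\pi q\tilde\pi^{-1}$ agrees at almost every point with one of the lifts of $\rho(q)$ to $\Gamma$, so it equals one of them. This gives an injective homomorphism $\delta\colon Q\to\Gamma$ lifting $\rho$. It is onto, since $\rho(Q)=\bar\Gamma$ and $|Q_0|=|\Gamma_0|$.

By construction, $\tilde\pi(y)\in\Gamma x(y)$. So $Y$ is a countable union of sets on each of which $x$ is injective and $\tilde\pi=g\circ x$ for a fixed $g\in\Gamma$. On each of them $\tilde\pi$ multiplies Haar measure by $t$. Since $\tilde\pi$ preserves Haar measure, $t=1$. We may then take $k=1$, so that $x$ is the given isomorphism, and $\tilde\pi\circ x^{-1}$ lies in the full group of $\cR$.
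\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:N}, we may assume that $\varphi(\vN(N))=\cA$ for an abelian normal subgroup $N\subseteq\Lambda$. The group $Q=\Lambda/N$ acts by automorphisms on $Y=\widehat N$. The action is essentially free because $\vN(N)$ is maximal abelian, and it is ergodic because $\Lambda$ is ICC. Its orbit relation is the relation of the Cartan pair $\vN(N)\subseteq\vN(\Lambda)$, so $\varphi$ identifies it with $\cR^t$.

By Theorem~\ref{thm:OE}, $t=1$. After conjugating by a unitary that normalises $A$, the restriction of $\varphi$ to $\vN(N)$ is induced by an affine homeomorphism that conjugates the actions through an isomorphism $\delta\colon Q\to\Gamma$. Hence $\varphi(\lambda_n)\in\T u_{\delta_0(n)}$ for an isomorphism $\delta_0\colon N\to V$. For $s\in\Lambda$, the unitary $\varphi(\lambda_s)u_{\delta(sN)}^*$ commutes with $A$, so it lies in $A$. It follows that $\delta_0(sns^{-1})=\delta(sN)\delta_0(n)$.
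\end{proof}

\section{Reconstruction of the number field}\label{sec:fields}

\subsection{From C*-algebras to factors}

\begin{proposition}\label{prop:Cstar}
Let $G=V\rtimes\Gamma$ with $\Gamma$ Zariski dense, and let $\Lambda$ be a countable group. If $C^*_r(\Lambda)$ is Morita equivalent to $C^*_r(G)$, then $\vN(\Lambda)\cong\vN(G)^t$ for some $t>0$.
\end{proposition}
\begin{proof}
A faithful extremal trace on $C^*_r(G)=C(X)\rtimes_r\Gamma$ restricts to an ergodic invariant measure on $X$ with full support. By (E1) and Lemma~\ref{lem:BQ}(i), this measure is $m$. Since the action is essentially free for $m$, the trace is the canonical one.

Both C*-algebras are unital, so $C^*_r(\Lambda)$ is a full corner of a matrix algebra over $C^*_r(G)$. Its centre is therefore trivial, and $\Lambda$ is ICC. So the canonical trace of $C^*_r(\Lambda)$ is faithful and extremal. The correspondence between traces on Morita equivalent algebras preserves both properties. Hence the canonical traces correspond up to a scalar, and the identification extends to the weak closures.
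\end{proof}

\subsection{The field isomorphism}

\begin{lemma}\label{lem:fitting}
Let $\Lambda$ be an extension of a Zariski dense group $\Gamma$ by the module $V$. Every abelian normal subgroup of $\Lambda$ is contained in $V$.
\end{lemma}
\begin{proof}
By Zariski density, the image of such a subgroup in $\Gamma$ lies in $\{\pm1\}$. If it contained a lift of $-1$, then taking commutators with $V$ would show that it contains $2V$. It would then not be abelian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
Clearly (i) implies (ii), and (ii) implies (iii) by Proposition~\ref{prop:Cstar}. A *-isomorphism as in (iii) amplifies to a *-isomorphism $\varphi\colon\vN(G_{K'})\to\vN(G_K)^t$, which is unique up to inner automorphisms. Apply Theorem~\ref{thm:main}. The subgroup $N$ is normal and maximal abelian, so $N=\cO_{K'}^2$ by Lemma~\ref{lem:fitting}. We obtain an additive isomorphism
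\[
\delta_0\colon\cO_{K'}^2\to\cO_K^2\quad\text{with}\quad\delta_0\,\SL_2(\cO_{K'})\,\delta_0^{-1}=\SL_2(\cO_K).
\]
The elementary matrices generate the ring $M_2(\cO_K)$. So the commutant of $\SL_2(\cO_K)$ in $\mathrm{End}_\Z(\cO_K^2)$ is the ring of scalars $\cO_K$, and the same holds for $K'$. Therefore
\[
\sigma(a)=\delta_0\circ a\circ\delta_0^{-1}
\]
defines a ring isomorphism $\cO_{K'}\to\cO_K$, which extends to the fields of fractions.

Two choices of the unitary $u$ in Theorem~\ref{thm:main} give affine homeomorphisms that differ by an affine element of the full group. Such an element belongs to $\SL_2(\cO_K)$. So $\delta_0$ is unique up to $\SL_2(\cO_K)$, and $\sigma$ depends only on the given *-isomorphism.
\end{proof}

The construction respects composition. When $\varphi$ is induced by a field isomorphism, it returns that field isomorphism.

\subsection{The automorphism group and the units}
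Let $\cR_K$ be the orbit relation of $\SL_2(\cO_K)\curvearrowright X$, and let $\Out(\cR_K)$ be its automorphism group modulo its full group.

\begin{proposition}\label{prop:out}
We have $\Out(\cR_K)\cong\cO_K^*\rtimes\Aut(K)$. In particular, $\Out(\cR_\Q)\cong\Z/2\Z$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:OE}, $\Out(\cR_K)$ is the normaliser of $\SL_2(\cO_K)$ in the affine group of $X$, modulo $\SL_2(\cO_K)$. The only fixed point of $\SL_2(\cO_K)$ in $X$ is $0$, so the normaliser consists of group automorphisms. By the commutant computation above, it is $\GL_2(\cO_K)\rtimes\Aut(K)$. The determinant gives the result.
\end{proof}

\section{Application: Groups with a given von Neumann algebra}\label{sec:groups}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
(i) If $H^2(\Gamma,V)=0$, then the extension in Theorem~\ref{thm:main} splits. This cohomology group vanishes when $\Gamma$ is free.

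(ii) Apply Theorem~\ref{thm:main} to $\Lambda=\Z^2\rtimes\Gamma'$. By Lemma~\ref{lem:fitting}, $N=\Z^2$, and so $\delta_0\in\GL_2(\Z)$ conjugates $\Gamma'$ onto $\Gamma$. The converse is clear.

(iii) Let $\Gamma=\SL_2(\cO_K)$. The central element $-1$ acts on $V$ by $-1$, so $H^2(\Gamma,V)$ is annihilated by $2$. It is therefore a quotient of $H^1(\Gamma,V/2V)$, which is finite because $\Gamma$ is finitely generated. This proves the first claim.

Now let $K=\Q$, so that $\Gamma=C_4*_{C_2}C_6$. For each of these cyclic groups $\langle g\rangle$ we have $H^2(\langle g\rangle,V)=0$ and $H^1(\langle g\rangle,V)=V/(1-g)V$. The latter group has order $2$, $4$ and $1$ for $C_4$, $C_2$ and $C_6$, respectively. Restriction from $C_4=\langle g\rangle$ to $C_2$ is multiplication by $1+g$, and it is injective because $(1+g)(1-g)=2$. The Mayer--Vietoris sequence gives $H^2(\Gamma,V)\cong\Z/2\Z$. So there is exactly one non-split extension $\Lambda$. By Lemma~\ref{lem:fitting}, it is not isomorphic to $G_\Q$.

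It remains to see that $\vN(\Lambda)\cong\vN(G_\Q)$. The algebra $\vN(V)$ is a Cartan subalgebra of $\vN(\Lambda)$ with relation $\cR_\Q$. This relation is treeable, since $\SL_2(\Z)$ is finitely generated and virtually free \cite{JKL}. Lift the partial isomorphisms of a treeing to partial isometries of $\vN(\Lambda)$ normalising $\vN(V)$. There are no nontrivial cycles, so products of these lifts along reduced paths trivialise the Feldman--Moore $2$-cocycle. Hence $\vN(\Lambda)$ is the untwisted von Neumann algebra of $\cR_\Q$, which is $\vN(G_\Q)$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{Rigidity for reduced group C*-algebras}
By Proposition~\ref{prop:Cstar}, each group in Corollary~\ref{cor:groups}(i) is determined, among all countable groups, by the Morita equivalence class of its reduced C*-algebra. These algebras are different from $\mathfrak A_K$, and our results do not address the Morita equivalence problem for $\mathfrak A_K$ posed in \cite{BT}.

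\subsection{Which extensions occur}
By Theorem~\ref{thm:main}, the groups with the same von Neumann algebra as $V\rtimes\Gamma$ are among the extensions of $\Gamma$ by $V$. For $K=\Q$ every extension occurs, by the argument in \S\ref{sec:groups} and the fact that subrelations of treeable relations are treeable \cite{JKL}. For other number fields, we do not determine here which extensions occur.

\end{document}
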